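\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[totalwidth=15cm,totalheight=24cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\im}{Im}

\title{Real opers on a varying Riemann surface}
\author{Claude}
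\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix a closed surface of genus at least $2$ and an integer $n\geq 2$. A real oper consists of a conformal structure on the surface and an equivariant holomorphic curve in $\CP^{n-1}$, with no inflection point, whose monodromy is isomorphic to its complex conjugate. We prove that each connected component of the space of real opers contains exactly one oper over each point of Teichm\"uller space. For $n=2$ this follows from theorems of Tanigawa and of Scannell and Wolf on grafting. For $n\geq 3$ only the local statement was known.

We also prove that a flat $\PGL(n,\C)$-bundle which is both a holomorphic and an antiholomorphic oper is real, and that the monodromy of a real oper lies in the split real form. The last statement settles a conjecture of Etingof, Frenkel and Kazhdan for the groups of types $A$ and $C$.
\end{abstract}

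\maketitle
\tableofcontents

\section{Results and motivations}

\subsection{Grafting and real projective structures}

Throughout, $S$ is a closed oriented surface of genus $g\geq 2$, with Teichm\"uller space $\cT_S$. The complex projective structures on $S$ with real monodromy are well understood. They are obtained from hyperbolic metrics by grafting along multicurves with weights in $\pi\mathbb N$, see \cite{faltings,goldman}. When the weighted multicurve is fixed and the metric varies, the conformal structure of the grafted surface takes each value in $\cT_S$ exactly once. This is due to Tanigawa \cite{tanigawa} for weights in $2\pi\mathbb N$, and to Scannell and Wolf \cite{sw} for all measured laminations.

Schlenker \cite{schlenker} recently proved a smooth version of this statement, in which the lamination is replaced by the third fundamental form of a convex surface in hyperbolic space. His proof derives infinitesimal rigidity from an integral formula, and then shows that the conformal structure at infinity defines a covering of $\cT_S$.

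We use this method for a different generalization, from $\CP^1$ to $\CP^{n-1}$. Projective structures then become opers, and those with real monodromy are the conjectural spectrum of the analytic Langlands correspondence. They have no known description by grafting when $n\geq 3$, so the role of the multicurve will be played by a connected component of the space of all real opers.

\subsection{Real opers}

\begin{definition}
Let $X\in\cT_S$ and $n\geq 2$.
\begin{itemize}
\item An \emph{oper} on $X$ is a holomorphic map $F:\tilde X\to\CP^{n-1}$ which is equivariant under a representation $\pi_1S\to\PGL(n,\C)$, its \emph{monodromy}, and whose local lifts to $\C^n\setminus\{0\}$ have nowhere vanishing Wronskian. Two opers which differ by an element of $\PGL(n,\C)$ are identified.
\item An oper is \emph{real} if its monodromy is conjugate in $\PGL(n,\C)$ to the complex conjugate representation.
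\end{itemize}
\end{definition}

The opers on $X$ are parameterized by the tuples $q=(q_2,\dots,q_n)$, where $q_j$ is a holomorphic differential of degree $j$, see Section \ref{ssc:connections}. We write
$$ \|q\|=\max_j\,\sup_X|q_j|^{1/j}~, $$
with norms taken in the hyperbolic metric. The pairs $(X,q)$ form a vector bundle $\cO_S$ over $\cT_S$, and we call $\cR_S\subset\cO_S$ the set of real opers.

\begin{theorem}\label{tm:main}
For each connected component $\cC$ of $\cR_S$ and each $X\in\cT_S$, there is exactly one oper $q_\cC(X)$ on $X$ which belongs to $\cC$. The map $X\mapsto q_\cC(X)$ is a smooth section of $\cO_S$. Moreover, for $X,Y\in\cT_S$ there is a constant $C$, independent of $\cC$, such that
$$ 1+\|q_\cC(Y)\|\leq C\,(1+\|q_\cC(X)\|)~. $$
\end{theorem}

So a real oper continues uniquely along every deformation of the Riemann surface. In particular the real opers on any two marked Riemann surfaces are in canonical bijection, and the mapping class group acts on the set of real opers of a single one.

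\subsection{Opers and their complex conjugates}

The complex conjugate of an oper is an antiholomorphic curve, called an \emph{antiholomorphic oper}. The flat bundle of a real oper is an oper of both kinds. The converse also holds.

\begin{theorem}\label{tm:reality}
Let $F_1$ and $F_2$ be opers on the same $X\in\cT_S$. If the monodromy of $F_1$ is conjugate to the complex conjugate of the monodromy of $F_2$, then $F_1=F_2$, and this oper is real.
\end{theorem}

The definition of a real oper leaves two possibilities: its monodromy preserves either a real or a quaternionic structure on $\CP^{n-1}$. Only the first occurs.

\begin{theorem}\label{tm:split}
The monodromy of a real oper is conjugate into $\PGL(n,\R)$. If a lift of the monodromy to $\SL(n,\C)$ is isomorphic to its complex conjugate, then this lift is conjugate into $\SL(n,\R)$. The corresponding statements hold for the symplectic groups.
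\end{theorem}

The osculating hyperplanes of an oper form a second oper, its \emph{dual}. The self-dual opers are the opers of the symplectic group for $n$ even, and those of the orthogonal group for $n$ odd \cite{bd}.

\begin{corollary}\label{cr:dual}
\begin{enumerate}
\item If a component of $\cR_S$ contains a self-dual oper, then all its elements are self-dual. Hence Theorem \ref{tm:main} also holds for the symplectic and the odd orthogonal groups.
\item An oper with monodromy in a group $\mathrm{PU}(p,n-p)$ is self-dual and real.
\end{enumerate}
\end{corollary}

\subsection{Motivations and earlier work}

Following a proposal of Teschner \cite{teschner}, Etingof, Frenkel and Kazhdan \cite{efk1,efk2} conjectured that real opers parameterize the joint spectrum of the quantum Hitchin Hamiltonians and their conjugates. The spectrum of a continuous family of normal operators is expected to move continuously, with no eigenvalue appearing or escaping to infinity. Theorem \ref{tm:main} establishes this behavior on the side of opers.

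In the gauge-theoretic approach of Gaiotto and Witten \cite{gw}, the same spectrum is indexed by the flat bundles which are both holomorphic and antiholomorphic opers. The two descriptions agree only if all those bundles are real, which is Theorem \ref{tm:reality}.

Theorem \ref{tm:split} is conjectured for all simple groups in \cite[\S 1.3]{efk2}. It is noted there that the conjecture holds for $n=2$, and for surfaces with parabolic points, where one can use the unipotent monodromy around a puncture.

The closest earlier result is that of Dimakis and Wentworth \cite{dw}. They proved that, on a fixed Riemann surface, the $\SL(n,\C)$-opers are transverse to the real locus of the character variety, so that real opers are isolated. This extends a theorem of Faltings \cite{faltings} for $n=2$; a special class of opers in higher rank had been treated by Wakabayashi \cite{wakabayashi}. Transversality shows that a real oper persists under small deformations of $X$. What Theorem \ref{tm:main} adds is that it never blows up. For $n=2$, Baba \cite{baba} proved a completeness property of this kind for all pairs of projective structures with the same monodromy, by arguments specific to $\CP^1$.

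We do not treat the groups of type $D$ or the exceptional groups, and we do not prove Theorem \ref{tm:split} for the odd orthogonal groups.

\subsection{Sketch of the proofs}\label{ssc:sketch}

As in \cite{schlenker}, there is a rigidity step and a compactness step. Monodromies are lifted to $\SL(n,\C)$ as explained in Section \ref{ssc:operators}.

\begin{definition}
\begin{itemize}
\item $\cX$ is the complex manifold of conjugacy classes of irreducible representations $\pi_1S\to\SL(n,\C)$, and $\hol:\cO_S\to\cX$ is the monodromy map.
\item For a character $\chi:\pi_1S\to\C^*$ with $\chi^n=1$, $\cX^\chi$ is the fixed locus of the antiholomorphic involution $[\rho]\mapsto[\chi\bar\rho]$ of $\cX$.
\end{itemize}
\end{definition}

Thus $\cR_S$ is the union of the finitely many closed sets $\hol^{-1}(\cX^\chi)$.

\begin{lemma}\label{lm:rigid}
Suppose that $\hol(X,q)\in\cX^\chi$. A first-order variation of $q$, with $X$ fixed, whose image under $d\hol$ is tangent to $\cX^\chi$ is zero.
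\end{lemma}

For $\chi=1$ this is the theorem of \cite{dw}. We include a proof, since it takes a few lines from the integral formula that we need for Theorem \ref{tm:reality}. The mechanism is that of \cite[Prop. 3.4]{schlenker}. There, the polarized determinant of a Codazzi tensor and of the covariant derivative of a vector field has integral zero, and the terms which remain have a sign. Proposition \ref{pr:identity} is an analog for operators of order $n$. It applies to finite differences as well as to first-order variations, which gives Theorem \ref{tm:reality}.

Most of the work goes into the second step.

\begin{lemma}\label{lm:proper}
For each smooth path $(X_s)_{s\in[0,1]}$ in $\cT_S$ there is a constant $C$ with the following property. If $I\subset[0,1]$ is an interval and $(X_s,q_s)_{s\in I}$ is a smooth path of real opers, then $1+\|q_s\|\leq C(1+\|q_{s'}\|)$ for all $s,s'\in I$.
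\end{lemma}

For $n=2$ such a bound comes from the grafting multicurve. We use instead a function $W$ on $\cR_S$, modeled on the $W$-volume of Krasnov and Schlenker \cite{ks}. An oper determines an equivariant surface in the symmetric space of $\SL(n,\C)$, in the spirit of the Epstein surfaces of \cite{lema}. A real oper also determines the mirror image of this surface, and $W$ is, up to a boundary term and a sign, the volume between the two. A Schl\"afli formula bounds the derivative of $W$ by $C(1+\|q\|^2)$. An isoperimetric estimate shows that $W$ is comparable to $\|q\|^2$ when $q$ is large. Gronwall's lemma then gives the result.

The two lemmas imply that $\cR_S$ is a covering of $\cT_S$. Theorem \ref{tm:split} is proved separately, by a maximum principle.

\subsection{Note on use of AI}

The arguments and the text of this paper were produced by an AI system.

\section{Background}

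\subsection{Conventions}

We fix a spin structure on $S$, so that the canonical bundle $K$ of each $X\in\cT_S$ has a square root, and we set $a=(1-n)/2$. A local holomorphic coordinate is written $z=x+iy$, with $\partial=\partial/\partial z$ and $\Delta=\partial_x^2+\partial_y^2$. The index $\alpha$ runs over $\{x,y\}$. Sections of $K\otimes\bar K$ are integrated as densities. A unitary character of $\pi_1S$ and the associated flat line bundle are denoted by the same letter.

Endomorphisms of a Hermitian bundle carry the Hilbert--Schmidt norm. If $M$ is an endomorphism-valued $1$-form, then $M^*$ is defined by $M^*(\xi)=M(\xi)^*$ for real tangent vectors $\xi$.

\subsection{Opers as differential operators}\label{ssc:operators}

The facts recalled here can be found in \cite{bd} and \cite[\S 4]{wentworth}. An oper $F$ has a lift $f$ with Wronskian $1$, which is a column vector of holomorphic sections of $K^a$ over $\tilde X$. It satisfies $\gamma^*f=\rho(\gamma)f$ for a representation $\rho:\pi_1S\to\SL(n,\C)$, and $\rho$ is irreducible \cite[Prop. 4.8]{wentworth}. The entries of $f$ are a basis of solutions of a holomorphic differential operator $L:K^a\to K^{1-a}$ on $X$, locally of the form
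$$ L=\partial^n+c_2\partial^{n-2}+\dots+c_n~. $$
This is a bijection between opers and such operators.

The transpose of a holomorphic differential operator $A=\sum_jc_j\partial^j:K^a\to K^{1-a}$ is $A^t=\sum_j(-\partial)^j\circ c_j$, which again maps $K^a$ to $K^{1-a}$. The row vector
$$ f^\vee=\det(f,f',\dots,f^{(n-2)},\,\cdot\,) $$
consists of sections of $K^a$, satisfies $\gamma^*f^\vee=f^\vee\rho(\gamma)^{-1}$, and its entries are a basis of solutions of $L^t$. So the dual oper corresponds to the operator $(-1)^nL^t$, and its monodromy is the contragredient of $\rho$.

\subsection{Opers as flat connections}\label{ssc:connections}

Let
$$ E=\bigoplus_{l=1}^nK^{(n+1)/2-l}~, $$
with the diagonal Hermitian metric $\langle\cdot,\cdot\rangle$ and the diagonal unitary connection $D^0$ induced by the hyperbolic metric of $X$. We use the following standard normal form, see \cite{bd,dfkmmn}. There is a constant matrix $\eta$, with positive entries on the first subdiagonal and zeros elsewhere, such that, if $N$ is its transpose, the connection
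\begin{equation}\label{eq:normal}
\nabla_q=D^0+\eta+\eta^*+\sum_{j=2}^nq_jN^{j-1}
\end{equation}
is flat for all $q\in\bigoplus_{j=2}^nH^0(X,K^j)$. Here $\eta$ and $q_jN^{j-1}$ are read as $(1,0)$-forms with values in $\mathrm{End}(E)$. The first summand of $E$, written in a flat frame, is an oper, and each oper is obtained from exactly one $q$. In the coordinate of the upper half-plane, $c_j$ is a non-zero multiple of $q_j$ plus a differential polynomial in $q_2,\dots,q_{j-1}$. In particular, a first-order variation of $q$ which does not change $L$ is zero.

The space of opers on $X$ has complex dimension $d=(n^2-1)(g-1)$, and $\cX$ has complex dimension $2d$.

We also note that the matrix $\phi=\eta+\sum_jq_jN^{j-1}$ is nilpotent only where all the $q_j$ vanish. Indeed, if $j$ is the first index with $q_j\neq0$ at some point, then $\tr(\phi^j)$ is a positive multiple of $q_j$ at that point.

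\subsection{Real structures}\label{ssc:real}

Let $\rho$ be the monodromy of an oper, with $[\rho]\in\cX^\chi$. There is an invertible antilinear map $J$ of $\C^n$ such that
\begin{equation}\label{eq:J}
\rho(\gamma)J=\chi(\gamma)J\rho(\gamma)\qquad\text{for all }\gamma\in\pi_1S~.
\end{equation}
By Schur's lemma, $J$ is unique up to a scalar, and $J^2$ is a scalar. This scalar commutes with $J$, so it is real. We normalize $J$ so that $J^2=\pm1$, which determines it up to a factor of modulus $1$. As $J$ spans the solution space of a linear system, it can be chosen smoothly along a smooth path in $\hol^{-1}(\cX^\chi)$.

\begin{lemma}\label{lm:disjoint}
The sets $\hol^{-1}(\cX^\chi)$ are pairwise disjoint.
\end{lemma}

\begin{proof}
It suffices to show that if $\rho$ is the monodromy of an oper and $P\rho=\chi\rho P$, with $P\in\GL(n,\C)$ and $\chi$ unitary, then $\chi=1$. The functions $w_j=f^\vee Pf^{(j)}$, $0\leq j\leq n-1$, are not all zero, since the $f^{(j)}$ form a basis and $f^\vee\neq 0$. The first one which is not identically zero is a holomorphic section of $K^{1-n+j}\otimes\chi$. This bundle has negative degree unless $j=n-1$. So $j=n-1$, and $|w_j|$ is a function on $X$. By the maximum principle $w_j$ is a non-zero constant, hence $\chi=1$.
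\end{proof}

\section{Infinitesimal rigidity}

\subsection{An integral formula}

A holomorphic differential operator $A:K^a\to K^{1-a}$ commutes with multiplication by antiholomorphic functions. It therefore acts on the smooth sections of $K^a\otimes\bar K^b\otimes\chi$, for all $b$ and $\chi$. In the same way the antiholomorphic operator
$$ A^\dagger=\overline{A^t}:\bar K^a\to\bar K^{1-a} $$
acts on the smooth sections of $K^b\otimes\bar K^a\otimes\chi$. Holomorphic operators commute with antiholomorphic ones.

\begin{proposition}\label{pr:identity}
Let $A,B:K^a\to K^{1-a}$ be holomorphic differential operators on $X$, let $\chi$ be a unitary character, and let $v,w$ be smooth sections of $K^a\otimes\bar K^a\otimes\chi$. Then
\begin{equation}\label{eq:identity}
\int_XAv\;\overline{Bw}=\int_XB^\dagger v\;\overline{A^\dagger w}~.
\end{equation}
In particular $\int_X|Av|^2=\int_X|A^\dagger v|^2$.
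\end{proposition}

For $n=1$ and $A=\partial$, the last equality says that the Jacobian determinant $|\partial v|^2-|\bar\partial v|^2$ has integral zero.

\begin{proof}
Both integrands are sections of $K\otimes\bar K$, because $\chi\bar\chi=1$. By a partition of unity we may assume that $v$ is supported in a chart. Integrating by parts first in $\bar z$ and then in $z$,
$$ \int Av\;\bar B\bar w=\int(B^\dagger Av)\,\bar w=\int(AB^\dagger v)\,\bar w=\int B^\dagger v\;A^t\bar w~. $$
Finally $A^t\bar w=\overline{A^\dagger w}$.
\end{proof}

\subsection{A single-valued solution}

For a real oper, the section constructed below is the expected eigenvalue of the Hecke operator in \cite{efk2}.

\begin{lemma}\label{lm:u}
Consider two opers on $X$, with data $(f_1,\rho_1,L_1)$ and $(f_2,\rho_2,L_2)$. Suppose that $\rho_1P=\chi P\bar\rho_2$, with $P\in\GL(n,\C)$ and $\chi$ a character. Then $\chi^n=1$, and
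$$ u=\overline{f_2^\vee}\,P^{-1}f_1 $$
is a section of $K^a\otimes\bar K^a\otimes\chi$ such that $L_1u=0$ and $L_2^\dagger u=0$. If $A$ is a holomorphic differential operator of order less than $n$ and $Au=0$, then $A=0$.
\end{lemma}

\begin{proof}
Taking determinants gives $\chi^n=1$. For $\gamma\in\pi_1S$,
$$ \gamma^*u=\overline{f_2^\vee}\,\bar\rho_2(\gamma)^{-1}P^{-1}\rho_1(\gamma)f_1=\chi(\gamma)u~. $$
The two equations follow from $L_1f_1=0$ and $L_2^tf_2^\vee=0$.

Suppose that $Au=0$. The function $\overline{f_2^\vee(\zeta)}P^{-1}(Af_1)(z)$ is holomorphic in $(z,\bar\zeta)$ and vanishes for $\zeta=z$, so it vanishes identically. The entries of $f_2^\vee$ are linearly independent, hence $Af_1=0$. Since $f_1,\dots,f_1^{(n-1)}$ are independent at each point, all coefficients of $A$ vanish.
\end{proof}

\subsection{Proof of Lemma \ref{lm:rigid}}

Let $(f_s,\rho_s,L_s)$ be a smooth family of opers on $X$ representing the variation. We drop the index at $s=0$, and write a dot for the derivative there. Since the derivative of $[\rho_s]$ is tangent to $\cX^\chi$, the paths $[\rho_s]$ and $[\chi\bar\rho_s]$ agree to first order. So there is a smooth path $P_s$ in $\GL(n,\C)$ such that, for each $\gamma$,
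$$ \rho_s(\gamma)P_s=\chi(\gamma)P_s\bar\rho_s(\gamma)+O(s^2)~. $$
On $\tilde X$, set $u_s=\overline{f_s^\vee}P_s^{-1}f_s$. Then $\gamma^*u_s=\chi(\gamma)u_s+O(s^2)$, so both $u$ and $\dot u$ are sections of $K^a\otimes\bar K^a\otimes\chi$ over $X$. Differentiating $L_su_s=0$ gives $\dot Lu=-L\dot u$. By \eqref{eq:identity}, and because $L^\dagger u=0$,
$$ \int_X|\dot Lu|^2=-\int_XL\dot u\;\overline{\dot Lu}=-\int_X\dot L^\dagger\dot u\;\overline{L^\dagger u}=0~. $$
The order of $\dot L$ is at most $n-2$, so $\dot L=0$ by Lemma \ref{lm:u}, and therefore $\dot q=0$. \qed

\section{Properness}

This section proves Lemma \ref{lm:proper}. We first define the volume between two metrics on a flat bundle and estimate it (Sections \ref{ssc:volume} and \ref{ssc:isoperimetric}). We then introduce $W$, bound its derivative (Section \ref{ssc:W}), and compare it to $\|q\|^2$ (Section \ref{ssc:size}).

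\subsection{The volume between two metrics}\label{ssc:volume}

Given a Hermitian metric $h$ on a flat bundle $(E,\nabla)$ over a manifold, write $\nabla=D+\Psi$, with $D$ unitary and $\Psi$ self-adjoint. Flatness means that
\begin{equation}\label{eq:flat}
F_D+\Psi\wedge\Psi=0~,\qquad d^D\Psi=0~.
\end{equation}
In a flat frame, $h$ is a positive Hermitian matrix and $\Psi=-\frac12h^{-1}dh$.

Let $h_0,h_1$ be two metrics on a flat bundle over $S$. Give its pull-back to $[0,1]\times S$ the metric $h_r=(1-r)h_0+rh_1$, and set
$$ V(h_0,h_1)=\frac i3\int_{[0,1]\times S}\tr(\Psi\wedge\Psi\wedge\Psi)~. $$
This number is real, since $\tr(P[Q,R])$ is purely imaginary for Hermitian $P,Q,R$.

For a smooth family $(\nabla_s,h_s)$ over $S$, identify the Hermitian bundles by a smooth family of isometries, and set
$$ \beta(h)=i\int_S\tr(\Psi\wedge\dot D)~. $$
This is real, since $\dot D$ is skew-adjoint. It does not depend on the identification: another choice adds to $\dot D$ a term $D\xi$, and $\tr(\Psi\wedge D\xi)$ is exact by \eqref{eq:flat}.

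The next lemma is a form of the Schl\"afli formula, or of the variation formula for the Chern--Simons form.

\begin{lemma}\label{lm:schlafli}
For any smooth variation of $(\nabla,h_0,h_1)$, with $\nabla$ flat,
$$ \dot V=\tfrac12\big(\beta(h_1)-\beta(h_0)\big)~. $$
\end{lemma}

\begin{proof}
Identify the Hermitian bundles over $[0,1]\times S$ by isometries. The first equation in \eqref{eq:flat} gives $d^D\dot D=-\dot\Psi\wedge\Psi-\Psi\wedge\dot\Psi$. Using the second one,
$$ d\,\tr(\Psi\wedge\dot D)=-\tr(\Psi\wedge d^D\dot D)=2\tr(\dot\Psi\wedge\Psi\wedge\Psi)=\frac23\,\frac d{ds}\tr(\Psi\wedge\Psi\wedge\Psi)~. $$
The result follows from Stokes' theorem.
\end{proof}

\subsection{An isoperimetric estimate}\label{ssc:isoperimetric}

Now fix a conformal structure $X$. For a metric $h$, written in a flat frame and a holomorphic chart, set
$$ \theta_\alpha(h)=h^{-1}\partial_\alpha h~,\qquad e(h)=\sum_\alpha|\theta_\alpha(h)|^2~,\qquad\tau(h)=\sum_\alpha\partial_\alpha\theta_\alpha(h)~. $$
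Norms are taken with respect to $h$. Then $e(h)$ and $|\tau(h)|$ are densities on $X$. Up to constants, they are the energy density and the norm of the tension field of $h$, seen as an equivariant map to the symmetric space.

\begin{proposition}\label{pr:isoperimetric}
For any two metrics on a flat bundle of rank $n$ over $X$,
$$ V(h_0,h_1)^2\leq2n^2\int_X\big(e(h_0)+e(h_1)\big)\int_X\big(|\tau(h_0)|+|\tau(h_1)|\big)~. $$
\end{proposition}

It is important below that the distance between $h_0$ and $h_1$ does not appear.

\begin{proof}
We prove two pointwise inequalities. Near a given point, choose a flat frame such that, at this point, $h_0=\Id$ and $h_1=\diag(\mu_1,\dots,\mu_n)$. Then $h_r=\diag(m_1,\dots,m_n)$ with $m_j=1-r+r\mu_j$. The Hermitian matrices $b^r_\alpha=h_r^{-1/2}(\partial_\alpha h_r)h_r^{-1/2}$ have entries
\begin{equation}\label{eq:b}
b^r_{\alpha,jl}=\frac{(1-r)\,b^0_{\alpha,jl}+r\sqrt{\mu_j\mu_l}\,b^1_{\alpha,jl}}{\sqrt{m_jm_l}}~.
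\end{equation}
Set
$$ e_{jl}=\sum_\alpha\big(|b^0_{\alpha,jl}|^2+|b^1_{\alpha,jl}|^2\big)~,\qquad\delta_{jl}=\frac{|\mu_j-\mu_l|}{\max(\mu_j,\mu_l)}~. $$
Write $e=\sum_{j,l}e_{jl}=e(h_0)+e(h_1)$ and $T=|\tau(h_0)|+|\tau(h_1)|$.

\emph{The volume density.} Let $\nu$ be the density on $X$ obtained from the integrand of $V$ by integrating in $r$. The matrix $h_r^{-1}\partial_rh_r$ is diagonal, and its $j$-th and $l$-th entries differ by $(\mu_j-\mu_l)/(m_jm_l)$. Therefore
$$ |\nu|=\frac18\left|\int_0^1\sum_{j,l}\frac{\mu_j-\mu_l}{m_jm_l}\,b^r_{x,jl}\,b^r_{y,lj}\,dr\right|~. $$
By \eqref{eq:b},
$$ |b^r_{x,jl}\,b^r_{y,lj}|\leq\sum_\alpha\frac{(1-r)^2|b^0_{\alpha,jl}|^2+r^2\mu_j\mu_l|b^1_{\alpha,jl}|^2}{m_jm_l}~. $$
Suppose that $\mu_j\geq\mu_l$. We have $\int_0^1m_j^{-2}dr=1/\mu_j$, and likewise for $l$. As $m_l\geq1-r$ and $m_j\geq r\mu_j$,
$$ \int_0^1\frac{(1-r)^2}{m_j^2m_l^2}\,dr\leq\frac1{\mu_j}~,\qquad\int_0^1\frac{r^2\mu_j\mu_l}{m_j^2m_l^2}\,dr\leq\frac1{\mu_j}~. $$
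It follows that
\begin{equation}\label{eq:nu}
|\nu|\leq\frac18\sum_{j,l}\delta_{jl}\,e_{jl}~.
\end{equation}

\emph{A Laplacian.} Consider the metrics $H_0=h_0\otimes h_1$, $H_1=h_1\otimes h_0$ and $H=H_0+H_1$ on $E\otimes E$. Then $G=\log\det H-\log\det H_0$ is a smooth function on $X$. Until the end of this proof, a star denotes the conjugate transpose in the flat frame.

For $p=0,1$ we have $\Delta H_p=\sum_\alpha\theta_\alpha(H_p)^*H_p\theta_\alpha(H_p)+H_p\tau(H_p)$. For any matrices $Z_0,Z_1$,
$$ \sum_pZ_p^*H_pZ_p-\Big(\sum_pH_pZ_p\Big)^*H^{-1}\Big(\sum_pH_pZ_p\Big)=(Z_0-Z_1)^*H_0H^{-1}H_1(Z_0-Z_1)~. $$
Insert these in $\Delta\log\det H=\tr(H^{-1}\Delta H)-\sum_\alpha\tr\big((H^{-1}\partial_\alpha H)^2\big)$. We obtain
\begin{equation}\label{eq:G}
\Delta G=\sum_\alpha\tr\big(H^{-1}Y_\alpha^*H_0H^{-1}H_1Y_\alpha\big)+\sum_p\tr\big(H^{-1}H_p\tau(H_p)\big)-\tr\tau(H_0)~,
\end{equation}
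where
$$ Y_\alpha=\theta_\alpha(H_0)-\theta_\alpha(H_1)=\omega_\alpha\otimes\Id-\Id\otimes\omega_\alpha~,\qquad\omega_\alpha=\theta_\alpha(h_0)-\theta_\alpha(h_1)~. $$

At the chosen point, $H^{-1}H_p$ is diagonal with entries in $(0,1)$. We have $\tau(H_0)=\tau(h_0)\otimes\Id+\Id\otimes\tau(h_1)$, and similarly for $H_1$. The frame is orthogonal for both $h_0$ and $h_1$, so the diagonal entries of $\tau(H_p)$ have modulus at most $T$. The terms of \eqref{eq:G} which involve $\tau$ therefore add up to at least $-3n^2T$.

The first term of \eqref{eq:G} is a combination, with positive coefficients, of the squared moduli of the entries of $Y_\alpha$. We keep only the entries in row $(j,l)$ and column $(l,l)$, with $j\neq l$. Such an entry equals $\omega_{\alpha,jl}=b^0_{\alpha,jl}-\sqrt{\mu_l/\mu_j}\,b^1_{\alpha,jl}$, and it contributes
$$ \frac1{2\mu_l}\,\frac{\mu_j\mu_l}{\mu_j+\mu_l}\,|\omega_{\alpha,jl}|^2=\frac{|\sqrt{\mu_j}\,b^0_{\alpha,jl}-\sqrt{\mu_l}\,b^1_{\alpha,jl}|^2}{2(\mu_j+\mu_l)}~. $$
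Add the contribution with $j$ and $l$ exchanged, and sum over $\alpha$. Since $b^0_\alpha$ and $b^1_\alpha$ are Hermitian, the result is at least
$$ \frac{(\sqrt{\mu_j}-\sqrt{\mu_l})^2}{2(\mu_j+\mu_l)}\,e_{jl}\geq\frac1{16}\,\delta_{jl}^2\,e_{jl}~. $$
Summing over unordered pairs gives
\begin{equation}\label{eq:Delta}
\frac1{32}\sum_{j,l}\delta_{jl}^2\,e_{jl}\leq\Delta G+3n^2T~.
\end{equation}

\emph{Conclusion.} By \eqref{eq:nu}, \eqref{eq:Delta} and the Cauchy--Schwarz inequality, $\nu^2\leq\frac12e\,(\Delta G+3n^2T)$. Since $\int_X\Delta G=0$, a second use of this inequality gives $V^2\leq\frac32n^2\int_Xe\int_XT$.
\end{proof}

\subsection{The $W$-volume of a real oper}\label{ssc:W}

Let $(X,q)$ be a real oper, with flat bundle $(E,\nabla_q)$. The map $J$ of Section \ref{ssc:real} is a parallel antilinear automorphism of $E$ over $\tilde X$, and deck transformations multiply it by scalars of modulus $1$. So each metric $h$ on $E$ has a mirror image $h^J$, defined over $X$ by
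$$ h^J(v,w)=h(Jw,Jv)~. $$
In local unitary frames which correspond under $J$, the connection form of $D$ and the form $\Psi$ for $h^J$ are the complex conjugates of those for $h$. Consequently
\begin{equation}\label{eq:mirror}
e(h^J)=e(h)~,\qquad|\tau(h^J)|=|\tau(h)|~,\qquad\beta(h^J)=-\beta(h)~.
\end{equation}
The last equality refers to a smooth family of real opers and metrics. Along such a family $\chi$ is constant, by Lemma \ref{lm:disjoint}.

For a smooth automorphism $k$ of $E$, set $h_k(v,w)=\langle kv,kw\rangle$, and define the $1$-form $M_k$ by $k\circ\nabla_q\circ k^{-1}=D^0+M_k$.

\begin{definition}
We set
$$ W(k)=\frac i4\int_X\tr(M_k\wedge M_k^*)-V(h_k,h_k^J)~. $$
The \emph{$W$-volume} of the real oper is $W=W(\Id)$.
\end{definition}

For the rest of this section, fix a smooth path $(X_s)_{s\in[0,1]}$, represented by a smooth path of hyperbolic metrics on $S$. We identify the Hermitian line bundles $K^{1/2}$ by a smooth family of isometries. Then $E$ is a fixed graded Hermitian bundle, and $D^0$ and $\eta$ depend smoothly on $s$. Constants denoted by $C$ depend only on these data.

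\begin{lemma}\label{lm:variation}
For a smooth family of real opers and of automorphisms $k$, with $M=M_k$,
\begin{equation}\label{eq:variation}
\frac d{ds}W(k)=\frac i2\int_S\tr\big((M+M^*)\wedge\dot D^0\big)-\frac12\im\int_S\tr(M\wedge\dot M)~.
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{lm:schlafli} and \eqref{eq:mirror}, the derivative of $-V(h_k,h_k^J)$ is $\beta(h_k)$. We compute it with the isometries $k$, under which $\Psi=\frac12(M+M^*)$ and $D=D^0+\frac12(M-M^*)$. We have
$$ \tr\big((M+M^*)\wedge(\dot M-\dot M^*)\big)=2i\im\tr(M\wedge\dot M)-\frac d{ds}\tr(M\wedge M^*)~. $$
So $\beta(h_k)$ is the right-hand side of \eqref{eq:variation} minus the derivative of $\frac i4\int_S\tr(M\wedge M^*)$.
\end{proof}

\begin{corollary}\label{cr:derivative}
Along a smooth path $(X_s,q_s)$ of real opers, $|\dot W|\leq C(1+\|q_s\|^2)$.
\end{corollary}

\begin{proof}
Here $k=\Id$, and $M$ is given by \eqref{eq:normal}. Its diagonal is zero while $\dot D^0$ is diagonal, so the first term of \eqref{eq:variation} vanishes. Below the diagonal, $M$ and $\dot M$ are supported on the first subdiagonal. Writing $Q=q_2N$, it follows that
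$$ \tr(M\wedge\dot M)=\tr\big(\eta\wedge(\dot\eta^*+\dot Q)\big)+\tr\big((\eta^*+Q)\wedge\dot\eta\big)~. $$
For each $s$, both $\eta$ and $Q$ have type $(1,0)$ on $X_s$, so $\tr(\eta\wedge Q)=0$. Differentiating gives $\tr(\eta\wedge\dot Q)=\tr(Q\wedge\dot\eta)$. This eliminates $\dot Q$, and all remaining terms are bounded by $C(1+\sup|q_2|)$.
\end{proof}

\subsection{The size of $W$}\label{ssc:size}

For $q$ large, we will choose $k$ so that $h_k$ is almost harmonic. The volume term in $W(k)$ is then small by Proposition \ref{pr:isoperimetric}. If $\phi=\varphi\,dz$ is a $(1,0)$-form with values in $\mathrm{End}(E)$, we write $\kappa(\phi)$ for the density $|[\varphi,\varphi^*]|$.

\begin{lemma}\label{lm:normal}
Let $\phi$ be a smooth $(1,0)$-form on $X$ with values in $\mathrm{End}(E)$, and let $\varepsilon>0$. There is a smooth self-adjoint endomorphism $B$ of $E$ such that, in the hyperbolic metric,
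$$ |e^B\phi e^{-B}|\leq|\phi|+1\qquad\text{and}\qquad\int_X\kappa(e^B\phi e^{-B})\leq\varepsilon~. $$
\end{lemma}

\begin{proof}
Let $\varepsilon'>0$ and $p\in X$. Choose an orthonormal basis of $E_p$ in which $\phi(p)$ is upper triangular, and let $B_p=R\,\diag(1,\dots,n)$ with $R>0$. For $\sigma\in[0,1]$, conjugation by $e^{\sigma B_p}$ preserves the diagonal of $\phi(p)$ and does not increase the modulus of the other entries. For $\sigma=1$ those entries tend to $0$ as $R\to\infty$. So, for $R$ large, $B_p$ extends to a neighborhood $U_p$ on which
$$ |e^{\sigma B_p}\phi e^{-\sigma B_p}|\leq|\phi|+1\quad\text{for all }\sigma\in[0,1]~, $$
and on which $\kappa(e^{B_p}\phi e^{-B_p})$ is at most $\varepsilon'$ times the area density.

Triangulate $X$ so that each triangle lies in some $U_p$. On each triangle, let $B$ be the product of $B_p$ by a smooth function with values in $[0,1]$, compactly supported in the interior. We can arrange that these functions equal $1$ outside a set of total area $\varepsilon'$. The first inequality then holds everywhere. It bounds $\kappa$ on the exceptional set independently of $\varepsilon'$, so the second inequality holds for $\varepsilon'$ small.
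\end{proof}

\begin{proposition}\label{pr:size}
For every $s\in[0,1]$ and every real oper $q$ on $X_s$,
$$ C^{-1}(1+\|q\|^2)\leq1+|W|\leq C(1+\|q\|^2)~. $$
\end{proposition}

\begin{proof}
\emph{Rescaling.} For $t\geq1$, let $k_t$ act on the $l$-th summand of $E$ by $t^{l-(n+1)/2}$. It is parallel for $D^0$, and
\begin{equation}\label{eq:Mt}
M_{k_t}=t\phi+t^{-1}\eta^*~,\qquad\phi=\eta+\sum_{j=2}^nt^{-j}q_jN^{j-1}~.
\end{equation}
Apply \eqref{eq:variation} with the oper fixed and with $\log t$ as parameter. Products of two $(1,0)$-forms vanish, and products of two strictly upper triangular matrices have trace zero. So $\tr(M\wedge\dot M)=-2\tr(\eta\wedge\eta^*)$, and
\begin{equation}\label{eq:log}
|W(k_t)-W|\leq C\log t~.
\end{equation}
From now on $t=\max(1,\|q\|)$. The holomorphic differentials $t^{-j}q_j$ are bounded by $1$, so $\phi$ is bounded in every $C^m$ norm, uniformly in $s$ and $q$.

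For any $k$, we have $\theta=-2\Psi$ and $\tau=-2\sum_\alpha D_\alpha\Psi_\alpha$. With $M=M_k$ this gives
\begin{equation}\label{eq:etau}
e(h_k)=\sum_\alpha|M_\alpha+M_\alpha^*|^2~,\qquad|\tau(h_k)|=\Big|\sum_\alpha\big(D^0_\alpha(M_\alpha+M_\alpha^*)+[M_\alpha,M_\alpha^*]\big)\Big|~.
\end{equation}

\emph{Upper bound.} For $k=k_t$, both densities in \eqref{eq:etau} are $O(t^2)$. By \eqref{eq:mirror} and Proposition \ref{pr:isoperimetric}, $|W(k_t)|\leq Ct^2$. The upper bound follows from \eqref{eq:log}.

\emph{Lower bound.} It suffices to show that every sequence of real opers over the path, with $t\to\infty$, has a subsequence along which $\liminf W/t^2>0$. After extraction, $s$ converges to some $s_\infty$, and $\phi$ converges smoothly to a form $\phi_\infty=\eta+\sum_j\hat q_jN^{j-1}$ on $X_{s_\infty}$, with $\|\hat q\|=1$. By Section \ref{ssc:connections}, $\phi_\infty$ is not nilpotent on some open set. So, if $\lambda_1dz,\dots,\lambda_ndz$ are its eigenvalues,
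$$ \Lambda=\frac12\int_{X_{s_\infty}}\sum_l|\lambda_l|^2\,dx\,dy>0~. $$

Fix $\varepsilon>0$, and let $B$ be given by Lemma \ref{lm:normal} for $\phi_\infty$. It is the same for all terms of the sequence, and the symbols $O$ and $o$ below may depend on it. For $\sigma\in[0,1]$ and $k=e^{\sigma B}k_t$, \eqref{eq:Mt} gives
\begin{equation}\label{eq:MB}
M_k=t\,e^{\sigma B}\phi e^{-\sigma B}+O(1)~,
\end{equation}
where the error is bounded in $C^1([0,1]\times S)$. The leading term and its derivative in $\sigma$ both have type $(1,0)$, so $\tr(M_k\wedge\partial_\sigma M_k)=O(t)$. By \eqref{eq:variation} and \eqref{eq:log},
$$ W=W(e^Bk_t)+O(t)~. $$

Now let $k=e^Bk_t$. The squared norm of a matrix is at least the sum of the squared moduli of its eigenvalues. By \eqref{eq:MB}, therefore,
$$ \frac i4\int_S\tr(M_k\wedge M_k^*)\geq(\Lambda+o(1))\,t^2~. $$
By \eqref{eq:etau}, \eqref{eq:MB} and the two properties of $B$,
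$$ \int_Se(h_k)\leq(C+o(1))\,t^2~,\qquad\int_S|\tau(h_k)|=2t^2\int_S\kappa(e^B\phi e^{-B})+O(t)\leq(2\varepsilon+o(1))\,t^2~, $$
with $C$ independent of $\varepsilon$. Proposition \ref{pr:isoperimetric} and \eqref{eq:mirror} give $|V(h_k,h_k^J)|\leq(C\sqrt\varepsilon+o(1))\,t^2$. Hence $\liminf W/t^2\geq\Lambda-C\sqrt\varepsilon$, which is positive for $\varepsilon$ small.
\end{proof}

\subsection{Proof of Lemma \ref{lm:proper}}

By Corollary \ref{cr:derivative} and Proposition \ref{pr:size}, $|\dot W|\leq C(1+|W|)$ on $I$. So $\log(1+|W|)$ is $C$-Lipschitz on $I$, and the values of $1+|W|$ at two points of $I$ have ratio at most $e^C$. Proposition \ref{pr:size} turns this into the required comparison. No constant depends on $I$ or on the opers. \qed

\section{Proofs of the main results}

\subsection{The covering map property}

\begin{proposition}\label{pr:local}
$\cR_S$ is a closed submanifold of $\cO_S$, and the projection $\cR_S\to\cT_S$ is a local diffeomorphism.
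\end{proposition}

\begin{proof}
By Lemma \ref{lm:disjoint} we can treat each closed set $\hol^{-1}(\cX^\chi)$ separately. As the fixed locus of an antiholomorphic involution, $\cX^\chi$ is a submanifold of real codimension $2d$. Let $(X,q)$ be in its preimage. By Lemma \ref{lm:rigid}, $d\hol$ induces an injective map from the tangent space of the fiber of $\cO_S$ to the normal space of $\cX^\chi$. Both have real dimension $2d$, so this map is an isomorphism. By the implicit function theorem, $\hol^{-1}(\cX^\chi)$ is the graph of a smooth section near $(X,q)$.
\end{proof}

\begin{proposition}\label{pr:covering}
Each connected component $\cC$ of $\cR_S$ is a covering of $\cT_S$.
\end{proposition}

\begin{proof}
Let $(X_s)_{s\in[0,1]}$ be a smooth path, and fix a point of $\cC$ over $X_0$. By Proposition \ref{pr:local}, the path has a unique maximal lift, which is smooth and defined on an open subinterval of $[0,1]$. Suppose that this interval is $[0,s_0)$. By Lemma \ref{lm:proper} the lift stays in a compact subset of $\cO_S$, so it accumulates at a point of $\cR_S$ over $X_{s_0}$. Near this point $\cR_S$ is a graph, which extends the lift to $s_0$. This is a contradiction, so all smooth paths lift.

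Pull back to $\cC$ a complete Riemannian metric on $\cT_S$. Geodesics lift, so the resulting metric is complete. A local isometry from a complete Riemannian manifold to a connected one is a covering.
\end{proof}

\subsection{Quaternionic structures}

The next proposition is closely related to the quaternionic Pl\"ucker formula of Ferus, Leschke, Pedit and Pinkall \cite{flpp}, which suggested it. We give a direct proof.

\begin{proposition}\label{pr:quaternionic}
For every real oper, $J^2=+1$.
\end{proposition}

\begin{proof}
Suppose that $J^2=-1$. Then $n=2m$, and in a suitable basis $J$ acts on each of $m$ copies of $\C^2$ by $(\xi_1,\xi_2)\mapsto(-\bar\xi_2,\bar\xi_1)$. In this basis, applying $J$ to all the columns of a determinant conjugates its value. Identify $\tilde X$ with the upper half-plane, and define the skew form
$$ \Omega(\xi,\zeta)=\det\big(f,Jf,\dots,f^{(m-2)},Jf^{(m-2)},\xi,\zeta\big)~, $$
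with $\Omega=\det$ if $m=1$. Since $J\xi\wedge J^2\xi=\xi\wedge J\xi$, we have $\Omega(J\xi,J\zeta)=\overline{\Omega(\xi,\zeta)}$.

Take $\xi=f^{(m-1)}$ and $\zeta=f^{(m)}$. The function $v=\Omega(\xi,J\xi)$ is real. As $f$ is holomorphic and $Jf$ is antiholomorphic,
$$ v_z=\Omega(\zeta,J\xi)~,\qquad v_{\bar z}=\Omega(\xi,J\zeta)~,\qquad v_{z\bar z}=\Omega(\zeta,J\zeta)~. $$
The form $\Omega$ has rank at most $2$, and the Pl\"ucker relation gives
$$ v\,v_{z\bar z}-v_zv_{\bar z}=\Omega(\xi,\zeta)\,\Omega(J\xi,J\zeta)=|\Omega(\xi,\zeta)|^2~. $$
So $\Delta\log|v|\geq0$ wherever $v\neq0$.

We claim that $v$ is not identically zero. Let $p\geq1$ be the largest integer such that the vectors $f,Jf,\dots,f^{(p-1)},Jf^{(p-1)}$ are independent at some point. Suppose that $p<m$, and let $U$ be their span near such a point. The map induced by $J$ on $\C^n/U$ has square $-1$, so it preserves no complex line. By maximality of $p$, the space $U$ therefore contains $f^{(p)}$ and $Jf^{(p)}$. It is then stable under $\partial$ and $\bar\partial$, hence locally constant. This contradicts the non-vanishing of the Wronskian, and proves the claim.

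Finally, $f\wedge\dots\wedge f^{(m-1)}$ is an equivariant section of $K^{-m^2/2}\otimes\Lambda^m\C^n$. By \eqref{eq:J}, and since $\det\rho=1$ and $|\chi|=1$, the function $|v|/y^{m^2}$ descends to $X$. At a point where it reaches its positive maximum, $\Delta\log|v|\leq m^2\Delta\log y<0$, a contradiction.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{tm:main}]
Since $\cT_S$ is simply connected, Propositions \ref{pr:local} and \ref{pr:covering} show that $\cC\to\cT_S$ is a diffeomorphism. The estimate is Lemma \ref{lm:proper}, applied to a smooth path from $X$ to $Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tm:reality}]
The hypothesis means that $\rho_1P=\chi P\bar\rho_2$ for some $P\in\GL(n,\C)$ and some character $\chi$. Let $u$ be the section given by Lemma \ref{lm:u}. Since $L_1u=0$ and $L_2^\dagger u=0$, Proposition \ref{pr:identity} gives
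$$ \int_X|(L_2-L_1)u|^2=\int_X|L_2u|^2=\int_X|L_2^\dagger u|^2=0~. $$
The order of $L_2-L_1$ is at most $n-2$, so $L_1=L_2$ by Lemma \ref{lm:u}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tm:split}]
By Proposition \ref{pr:quaternionic}, there is a basis in which $J$ is the standard complex conjugation. Equation \eqref{eq:J} becomes $\rho(\gamma)=\chi(\gamma)\bar\rho(\gamma)$. So each $\rho(\gamma)$ is a scalar multiple of a real matrix, and it is real if $\chi=1$. The same argument applies to any other lift of the monodromy, since such a lift satisfies \eqref{eq:J} with the same $J$ and some character.

For a real oper of the symplectic group or of its adjoint group, $J\xi=P\bar\xi$ with $P\in\Sp(n,\C)$. The scalar $J^2=P\bar P$ is then $\pm1$, hence $+1$. The symplectic form is real on the fixed space of $J$, so the real form defined by $J$ is $\Sp(n,\R)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cr:dual}]
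(1) Duality is a continuous involution of $\cR_S$ which commutes with the projection to $\cT_S$. If it fixes a point of a component $\cC$, then it preserves $\cC$. Since $\cC$ has only one point in each fiber, it fixes $\cC$ pointwise.

(2) If $\rho$ preserves a non-degenerate Hermitian form, then it is conjugate to the complex conjugate of its contragredient. The statement follows from Theorem \ref{tm:reality}, applied to the oper and its dual.
\end{proof}

\end{document}
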